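\documentclass[a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\AND}{\textsc{And}}
\newcommand{\OR}{\textsc{Or}}
\newcommand{\NOT}{\textsc{Not}}
\newcommand{\aop}{\textsc{And}-\textsc{Or} path}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\lca}{lca}
\DeclareMathOperator{\KL}{KL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Nested And-Or Paths and the Optimum\\ Size-Depth Trade-Off for Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much a Boolean formula over $\{\land,\lor,\lnot\}$ may have to grow when its depth is reduced.
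A single \aop{} on $n$ inputs, such as a carry bit of an adder, has a formula of depth $(1+o(1))\log_2 n$ and nearly linear size.
We show that this fails once \aop s are nested.
We construct read-once functions on $n$ inputs such that, for every $d$ with $6\log_2 n\le d\le n^{1/4}$, the smallest formula of depth at most $d$ has size
\[
 n^{1+\Theta(1/\log_2(d/\log_2 n))}\,.
\]
The lower bound is new. Up to the constant hidden in the exponent, it matches the general restructuring method of Bshouty, Cleve and Eberly and of Bonet and Buss.
In particular, the polynomial increase in size in Spira's theorem is unavoidable.
Moreover, every circuit over $\{\land,\lor,\lnot\}$ for our functions has depth at least $(1+c)\log_2 n$ for a constant $c>0$.
Such a gap between depth and the logarithm of formula size was known for monotone circuits, but not in the presence of negations.
\end{abstract}

\section{Introduction}

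A Boolean formula is \emph{read-once} if no variable occurs in it twice. The least balanced read-once formula is the \aop
\[
 t_0\land(t_1\lor(t_2\land(\dots t_{n-1})\dots))\,,
\]
which describes a carry bit in binary addition. Its depth is $n-1$, but it can be restructured so that the depth drops to $(1+o(1))\log_2 n$. Brenner and Hermann \cite{BH} showed that this remains possible if the inputs have arrival times $a(t_i)\in\mathbb N$. With $W:=\sum_i 2^{a(t_i)}$, the output can be computed by time
\begin{equation}\label{eq:BH}
 \log_2 W+\log_2\log_2 n+\log_2\log_2\log_2 n+4.3\,,
\end{equation}
while $\log_2 W$ is a lower bound for any function that depends on all inputs.

We ask whether arbitrary formulas can be restructured as cheaply as paths. Does every formula of size $n$ have an equivalent circuit of depth $(1+o(1))\log_2 n$? Does it at least have an equivalent formula of depth $\mathcal O(\log_2 n)$ and size $n^{1+o(1)}$? We answer both questions negatively and determine the trade-off between size and depth.

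\subsection{Applications of Formula Restructuring}

In timing optimization for VLSI chips, critical paths are extracted from the logic and rebuilt as fast \aop{} circuits \cite{BHpractice}. The side inputs of such a path are outputs of other paths, which is one reason why arrival times are needed. If a whole tree of logic is rebuilt path by path, the additive loss in (\ref{eq:BH}) is incurred once per level of nesting. Our results show that a loss proportional to the number of levels cannot be avoided in general, however the tree is rebuilt from \AND, \OR{} and \NOT{} gates.

In complexity theory, restructuring shows that polynomial formula size and logarithmic depth are equivalent. Versions that increase the size only slightly are used to transfer lower bounds from shallow formulas to all formulas, see, e.g., Chukhin, Kulikov and Mihajlin \cite{CKM}. Our trade-off determines the loss in any such general transfer.

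\subsection{Previous Work}

Spira \cite{Spira} proved that every formula of size $n$ has an equivalent formula of depth $\mathcal O(\log_2 n)$ and polynomial size; Brent \cite{Brent} treated arithmetic formulas. Over $\{\land,\lor,\lnot\}$, Khrapchenko \cite{Khr78} obtained depth about $1.73\log_2 n$. Bshouty, Cleve and Eberly \cite{BCE} and, with a simpler proof for Boolean formulas, Bonet and Buss \cite{BB} showed that size $n^{1+\varepsilon}$ and depth $2^{\mathcal O(1/\varepsilon)}\log_2 n$ can be achieved simultaneously. For \aop s, depth $\log_2 n+\log_2\log_2 n+\mathcal O(1)$ suffices, see Grinchuk \cite{Grinchuk} and Brenner and Silvanus \cite{BS}.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Reference & Negations & Lower bound on depth & Formula size at depth $\mathcal O(\log n)$\\
\midrule
\cite{CW} & no & $\log n+\log\log n-\mathcal O(1)$ & $\Omega(n\log n)$\\
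\cite{Sergeev} & no & $1.06\log n$ & --\\
\cite{CWS}; \cite{Khr08} & yes & $\log n+0.15\log\log\log n-\mathcal O(1)$ & $\Omega\big(\frac{n\log\log n}{\log\log\log\log n}\big)$\\
Here & yes & $(1+c)\log n$ & $n^{1+\Omega(1)}$\\
\bottomrule
\end{tabular}
\caption{Lower bounds for restructuring formulas of size $n$. Logarithms are binary.}\label{tab}
\end{table}

The known lower bounds are much weaker, see Table~\ref{tab}. Commentz-Walter \cite{CW} showed that the product of size and depth of a monotone formula for an \aop{} is $\Omega(n\log_2^2 n)$. Commentz-Walter and Sattler \cite{CWS} proved a smaller bound with negations, from which Khrapchenko \cite{Khr08} derived a bound on the depth of adders. Coppersmith and Schieber \cite{CS} separated depth from the logarithm of formula size by a constant factor for monotone arithmetic computations. Sergeev \cite{Sergeev} obtained such a separation, with factor $1.06$, for monotone Boolean formulas. For gates of unbounded fan-in, superpolynomial lower bounds are known when the depth is required to be sublogarithmic, see Rossman \cite{Rossman} and, in the monotone arithmetic case, Fournier et al.\ \cite{FLMST}.

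We know of no earlier constant-factor separation over $\{\land,\lor,\lnot\}$. We also know of no earlier proof, even for monotone formulas, that depth $C\log_2 n$ forces a polynomial increase in size for every constant $C$.

\subsection{Our Contribution}

We construct explicit monotone read-once functions $\varphi_n$ on $n$ inputs with the following property. There is a constant $c>0$ such that, for large $n$ and all $d$ with $2\log_2 n\le d\le n^{1/4}$, every formula over $\{\land,\lor,\lnot\}$ of depth at most $d$ for $\varphi_n$ has size at least
\[
 n^{1+c/\log_2(d/\log_2 n)}\,.
\]
This holds even if gates of unbounded fan-in are allowed. There are three main consequences.
\begin{itemize}
\item The trade-off of \cite{BCE,BB} is optimum up to the constant in the exponent. For size $n^{1+\varepsilon}$, depth $2^{\Theta(1/\varepsilon)}\log_2 n$ is necessary and sufficient in the worst case.
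\item The smallest product of size and depth is $n\,2^{\Theta(\sqrt{\log_2 n})}$ in the worst case.
\item Every circuit for $\varphi_n$ over $\{\land,\lor,\lnot\}$, of any size, has depth at least $(1+c)\log_2 n$.
\end{itemize}
Our constant $c$ is very small, and we have not optimized it. In particular, we do not improve Sergeev's factor $1.06$ for monotone circuits.

The proof is information-theoretic and builds on several known ideas. We run the protocol of Karchmer and Wigderson \cite{KW} on two inputs that differ in one variable, as in Khrapchenko's method \cite{Khr71}, and bound the size by the entropy of the leaf that is reached, compare \cite{GMWW}. The inputs resemble the hard inputs of Saks and Wigderson \cite{SW}. Conditioning on the differing variable is akin to conditional information cost \cite{BJKS}, which was applied to read-once functions in \cite{JKR,LS}. Proceeding level by level is familiar from pointer chasing \cite{NW}, and pairs of indices with a common prefix of random length are used in lower bounds for comparing integers \cite{Viola}. The new part is a way of locating, for many levels of nesting, an approximate copy of an \aop{} inside any small formula, such that the depths of these copies add up.

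Section~\ref{sec:prelim} states the problem and introduces nested \aop s and a distribution on their inputs. Section~\ref{sec:main} contains the main step: small formulas for nested paths are deep. Section~\ref{sec:hard} constructs $\varphi_n$ and derives the trade-off. Section~\ref{sec:general} treats circuits and other models.

\section{Preliminaries}\label{sec:prelim}

\subsection{Problem Formulation}

From now on, $\log$ denotes $\log_2$. For a sequence $x=(x_1,x_2,\dots)$, we write $x_{<r}:=(x_1,\dots,x_{r-1})$, and similarly $x_{\le r}$. In a rooted tree, each node counts as its own ancestor and descendant, and $\lca(v,v')$ is the common ancestor of $v$ and $v'$ farthest from the root.

\begin{definition}
A \emph{formula} $F$ is a rooted binary tree whose leaves are labeled by variables or negated variables and whose inner nodes are \AND{} or \OR{} gates. An \AND{} gate has \emph{type} $1$, and an \OR{} gate has type $0$. The \emph{size} $L(F)$ is the number of leaves, and the \emph{depth} $D(F)$ is the maximum number of gates on a path from the root to a leaf.

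For a gate $v$, let $\ell(v)$ be the number of maximal runs of gates of equal type on the path from the root to $v$. The \emph{alternation depth} is $A(F):=\max_v\ell(v)\le D(F)$.
\end{definition}

By De Morgan's laws, allowing negations only at the leaves is no restriction. Fixing some variables and eliminating the resulting constants increases neither size nor alternation depth.

\begin{problem}[Formula Restructuring Problem]
Determine the smallest number $L^*(n,d)$ such that every formula of size at most $n$ has an equivalent formula of depth at most $d$ and size at most $L^*(n,d)$.
\end{problem}

We use the following upper bound only to show that our lower bounds are tight.

\begin{theorem}[Bonet and Buss \cite{BB}]\label{thm:BB}
For every integer $\kappa\ge2$, every formula of size $n$ has an equivalent formula of depth at most $3\ln(2)\,\kappa\log n$ and size at most $n^{1+1/(1+\log(\kappa-1))}$.
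\end{theorem}

In the rest of this section and in Section~\ref{sec:main}, we fix integers $k\ge1$ and $m=2^{h+2}$ with $h\ge2$. The elements of $\{0,\dots,m-1\}$ are called \emph{indices}. A \emph{pair} is an ordered pair of distinct indices.

\begin{definition}
Let $g(t_0,\dots,t_{m-1}):=t_0\land(t_1\lor(t_2\land(\dots t_{m-1})\dots))$. The \emph{nested \aop} $f_{m,i}$ is a single variable for $i=0$. For $i\ge1$, it arises by applying $g$ to $m$ copies of $f_{m,i-1}$ on disjoint \emph{blocks} of variables.
\end{definition}

Thus, $f_{m,k}$ has a monotone read-once formula. Its $m^k$ variables are addressed by sequences of $k$ indices, starting with the outermost block.

For a pair $(j,j')$, we set $\type(j,j'):=1$ if $\min\{j,j'\}$ is even, and $\type(j,j'):=0$ otherwise. This is the type of the gate at which $t_j$ and $t_{j'}$ meet in the formula defining $g$.

\begin{lemma}\label{lem:restrict}
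For each set $\{j,j'\}$ of two indices, the other variables of $g$ can be fixed such that $g$ becomes $t_j\land t_{j'}$ if $\type(j,j')=1$, and $t_j\lor t_{j'}$ if $\type(j,j')=0$.
\end{lemma}
\begin{proof}
Let $j<j'$. For $i<j'$ with $i\ne j$, set $t_i:=1$ if $i$ is even and $t_i:=0$ if $i$ is odd. For all $i>j'$, set $t_i:=1$ if $j'$ is even and $t_i:=0$ if $j'$ is odd.
\end{proof}

\subsection{Recursive Input Construction}

We first choose a distribution on pairs. The binary representation of an index consists of a leading bit, $h$ \emph{middle bits} and a last bit.

\begin{definition}
Let $\omega_1$ be the uniform distribution on pairs. To draw $(j,j')$ from $\omega_2$, choose $j$ and one of the $h$ middle positions uniformly and independently. Then choose $j'$ uniformly among the indices that first differ from $j$ at this position. Set $\omega:=\frac12(\omega_1+\omega_2)$.
\end{definition}

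The distribution $\omega$ is symmetric, and its marginals are uniform. Only these two properties are needed before Lemma~\ref{lem:path}.

\begin{definition}
Let $b\in\{0,1\}$. The only \emph{$b$-configuration} of height $0$ is $b$ itself. A $b$-configuration of height $i\ge1$ is an unordered set
\[
 \{(j,\xi),(j',\xi')\}\,,
\]
where $(j,j')$ is a pair, $\xi$ is a $b$-configuration and $\xi'$ is a $\type(j,j')$-configuration, both of height $i-1$. The distribution $\mu_i^b$ on $b$-configurations of height $i$ is defined recursively: draw $(j,j')$ from $\omega$, and then independently draw $\xi$ from $\mu_{i-1}^b$ and $\xi'$ from $\mu_{i-1}^{\type(j,j')}$.
\end{definition}

A configuration of height $i$ describes an assignment to the variables of $f_{m,i}$. For $i=0$, this is the value $b$. Otherwise, blocks $j$ and $j'$ are assigned according to $\xi$ and $\xi'$, and each other block is filled with the constant given by Lemma~\ref{lem:restrict}. By induction, $f_{m,i}$ has value $b$ on every $b$-configuration. In particular, no configuration is both a $0$- and a $1$-configuration.

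We now define our probability space. Independently for each \emph{level} $r=1,\dots,k$, draw a pair $(J_r,J'_r)$ from $\omega$ and then a configuration $U_r$ from $\mu_{k-r}^{\type(J_r,J'_r)}$. Write
\[
 Z_r:=(J'_r,U_r)\,,\qquad J:=(J_1,\dots,J_k)\,,\qquad Z:=(Z_1,\dots,Z_k)\,.
\]
For $b\in\{0,1\}$, define
\begin{equation}\label{eq:X}
 X^b_k:=b\,,\qquad X^b_{r-1}:=\{(J_r,X^b_r),(J'_r,U_r)\}\quad\text{for } r=k,\dots,1\,,\qquad X^b:=X^b_0\,.
\end{equation}
Then $X^b_r$ has distribution $\mu^b_{k-r}$ and depends only on the levels after $r$. The assignments described by $X^1$ and $X^0$ differ exactly in the variable with address $J$, and $J$ is uniformly distributed.

\begin{lemma}\label{lem:mirror}
Fix a level $r$, a value of $J_{<r}$ and $b\in\{0,1\}$. Then $X^b$ and $(Z_{<r},X^b_{r-1})$ determine each other. In particular, $X^b$ determines the set $\{J_r,J'_r\}$. If $\type(J_r,J'_r)=b$, then, given $X^b$, each of its two elements equals $J_r$ with probability $\frac12$. Otherwise, $X^b$ determines $J_r$.
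\end{lemma}
\begin{proof}
The first statement follows from (\ref{eq:X}). The tuple $(J_r,X^b_r,J'_r,U_r)$ is independent of $(J_{<r},Z_{<r})$. If $\type(j,j')=b$, it takes the values $(j,\xi,j',\xi')$ and $(j',\xi',j,\xi)$ with the same probability $\omega(j,j')\mu^b_{k-r}(\xi)\mu^b_{k-r}(\xi')$. Otherwise, only one of the two elements of $X^b_{r-1}$ contains a $b$-configuration.
\end{proof}

\subsection{Size and Entropy}

We write $H$ for entropy, $I$ for mutual information and $\KL$ for relative entropy, all in bits. We use their chain rules, Fano's inequality, and Pinsker's inequality in the weak form
\begin{equation}\label{eq:pinsker}
 |P(E)-Q(E)|\le\sqrt{\KL(P\,\|\,Q)}\qquad\text{for every event }E\,,
\end{equation}
see Cover and Thomas \cite{CT}.

Let $F$ be a formula for $f_{m,k}$. At a gate of type $1-b$, a $b$-configuration $x$ of height $k$ \emph{selects} the left child if this child has value $b$ on $x$, and the right child otherwise. Starting at the root, follow the selection of $X^1$ at \OR{} gates and that of $X^0$ at \AND{} gates. Let $\Pi$ be the leaf that is reached.

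\begin{lemma}\label{lem:size}
The leaf $\Pi$ determines $J$, and $H(\Pi\mid J)\le\log(L(F)/m^k)$.
\end{lemma}
\begin{proof}
By induction along the path, every visited node has value $1$ on $X^1$ and value $0$ on $X^0$. Hence, $\Pi$ is labeled by the variable with address $J$. This gives $\log L(F)\ge H(\Pi)=H(J)+H(\Pi\mid J)$, where $H(J)=\log m^k$.
\end{proof}

\section{Bounding the Depth for Given Size}\label{sec:main}

We fix the constants
\[
 \eta:=2^{-23}\,,\qquad\theta:=\eta^2/4=2^{-48}\,,\qquad\delta:=2^{-100}\,.
\]
This section is devoted to the following statement.

\begin{theorem}\label{thm:main}
Let $m\ge16$ be a power of two, let $k\ge1$, and let $F$ be a formula for $f_{m,k}$ with $L(F)\le2^{\delta k}m^k$. Then $A(F)\ge\delta k\sqrt m$.
\end{theorem}

\begin{rem}
It is not enough to restrict $F$ to each single level and to apply a trade-off for one \aop. The same duplicated leaves might then account for the size on all levels, and the same gates for the depth. We need the factors in size to multiply and the depths to add up.

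We therefore consider an observer who learns $J_1,J_2,\dots$ in this order. On some levels, the observer also asks whether $\Pi$ lies below a certain node. This node depends on the current index $J_r$, so each such level comes with a family of $m$ nodes. If $F$ is small, their parents typically meet in gates of the same types as the inputs of $g$ do (Lemma~\ref{lem:types}). This forces about $\sqrt m$ alternations (Lemma~\ref{lem:path}). With constant probability, the answer confines all later questions to the subtree of the chosen parent, so these alternations add up (Lemma~\ref{lem:depth}).
\end{rem}

We fix a formula $F$ for $f_{m,k}$ and start by describing the questions.

\begin{definition}
For a node $w$ of $F$, the \emph{test} $T_w$ maps each leaf $z$ to an \emph{outcome} in $\{*,0,1\}$. We set $T_w(z):=*$ if $z$ is a descendant of $w$, and $T_w(z):=\type(\lca(z,w))$ otherwise.

Given a distribution on the leaves, a \emph{marker} is a node $w$ with a parent $v$ such that
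\[
 \Pr[T_w=*]\ge\tfrac13\qquad\text{and, unless $w$ is a leaf,}\qquad\Pr[T_w=\type(v)]\ge\tfrac16\,.
\]
\end{definition}

\begin{lemma}
Every distribution on the leaves of $F$ has a marker.
\end{lemma}
\begin{proof}
Start at the root and repeatedly move to a child whose subtree has maximum probability. Stop at the first node $w$ that is a leaf or for which one of the outcomes $0$ and $1$ of $T_w$ has probability at least $\frac16$. This is not the root, so $w$ has a parent $v$. As we did not stop at $v$, we have $\Pr[T_v=*]>\frac23$ and hence $\Pr[T_w=*]>\frac13$. When passing from $T_v$ to $T_w$, only the outcome $\type(v)$ can gain probability. This yields the second condition.
\end{proof}

\begin{definition}\label{def:process}
We define random variables $M_1,\dots,M_k$ recursively. Given $M_{<r}$, set $S_r:=(J_{<r},M_{<r})$ and
\[
 \alpha_r:=I(J_r;M_{<r}\mid J_{<r})+\sum_{b\in\{0,1\}}I(J_r;M_{<r}\mid J_{<r},X^b)\,.
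\]
Level $r$ is \emph{active} if $\alpha_r\le\theta$. In this case, for each value $(s,j)$ of $(S_r,J_r)$, choose a marker $w(s,j)$ for the distribution of $\Pi$ given $(S_r,J_r)=(s,j)$. Denote its parent by $v(s,j)$, and set
\[
 M_r:=T_{w(S_r,J_r)}(\Pi)\,.
\]
If level $r$ is not active, let $M_r$ be constant. Finally, set $M:=(M_1,\dots,M_k)$ and $S_{k+1}:=(J,M)$.
\end{definition}

Here and below, a \emph{value} of a random variable is one of positive probability. Each $\alpha_r$ is a number, so the set of active levels is not random. We denote its cardinality by $N$. Since $\Pi$ determines $J$, it also determines $M$.

\begin{lemma}\label{lem:active}
We have $N\ge\theta k/6$.
\end{lemma}
\begin{proof}
Replacing $M_{<r}$ by $M$ can only increase the terms of $\alpha_r$. The chain rule then gives
\[
 (k-N)\theta\le\sum_{r=1}^k\alpha_r\le I(J;M)+\sum_{b}I(J;M\mid X^b)\le3H(M)\le3N\log3\le5N\,.\qedhere
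\]
\end{proof}

For a value $s$ of $S_r$, let $u(s)$ be the gate farthest from the root that is an ancestor of $\Pi$ with probability $1$ given $S_r=s$. If level $r$ is active, define its \emph{progress} at $s$ by
\[
 \Delta_r(s):=\E\big[\ell(v(s,J_r))-\ell(u(s))\bigm|S_r=s\big]\,.
\]

\begin{lemma}\label{lem:depth}
Each gate $v(s,j)$ is a descendant of $u(s)$, and $\sum_{r\text{ active}}\E[\Delta_r(S_r)]\le3A(F)$.
\end{lemma}
\begin{proof}
Given $(S_r,J_r)=(s,j)$, some value of $\Pi$ is a descendant of $w(s,j)$. Both $u(s)$ and $v(s,j)$ lie on the path to this leaf. If $u(s)$ were a proper descendant of $v(s,j)$, it would be a descendant of $w(s,j)$. Then $w(s,j)$ would be a gate whose test has outcome $*$ with probability $1$, which is impossible for a marker.

For every $r$, the gate $u(S_{r+1})$ is a descendant of $u(S_r)$. If $r$ is active and $M_r=*$, it is even a descendant of $v(S_r,J_r)$. Given any value of $(S_r,J_r)$, this outcome has probability at least $\frac13$. Hence,
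\[
 \E\big[\ell(u(S_{r+1}))-\ell(u(S_r))\big]\ge\tfrac13\E[\Delta_r(S_r)]
\]
for active $r$, and the left-hand side is non-negative for all $r$. Its sum over $r$ is at most $A(F)$.
\end{proof}

The next lemma is the only place where the size of $F$ enters. For $b\in\{0,1\}$, set
\[
 \beta^b_r:=I(Z_r;M_{<r},X^b_r\mid J_{\le r})+I(Z_{\le r};M_r\mid J_{\le r},M_{<r},X^b_r)\,.
\]

\begin{lemma}\label{lem:beta}
For $b\in\{0,1\}$, we have $\sum_{r=1}^k\beta^b_r\le\log(L(F)/m^k)$.
\end{lemma}
\begin{proof}
Let $\psi_r:=I(Z_{\le r};M_{\le r},X^b_r\mid J_{\le r})$, so $\psi_0=0$. We apply the chain rule twice, first splitting off $M_r$ and then $Z_r$. This yields
\[
 \psi_r=\beta^b_r+I(Z_{<r};M_{<r},X^b_r\mid J_{\le r},Z_r)\,.
\]
The levels are independent, and $(J_r,Z_r,X^b_r)$ determines $X^b_{r-1}$. Therefore, the last term equals
\begin{align*}
 &H(Z_{<r}\mid J_{<r})-H(Z_{<r}\mid J_{\le r},Z_r,M_{<r},X^b_r)\\
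 &\qquad\ge H(Z_{<r}\mid J_{<r})-H(Z_{<r}\mid J_{<r},M_{<r},X^b_{r-1})=\psi_{r-1}\,.
\end{align*}
It follows that $\sum_r\beta^b_r\le\psi_k=I(Z;M\mid J)\le H(M\mid J)\le H(\Pi\mid J)$. Now apply Lemma~\ref{lem:size}.
\end{proof}

We split $\alpha_r+\beta^0_r+\beta^1_r$ according to the value of $S_r$.

\begin{definition}
Let $s$ be a value of $S_r$. Write $P_s$ and $\E_s$ for probability and expectation given $S_r=s$, and $\Pr$ for the unconditioned probability. The \emph{defect} $\varepsilon_r(s)$ is the sum of
\begin{equation}\label{D1}
 \KL\big(P_s(J_r)\,\|\,\Pr(J_r)\big)
\end{equation}
and, for both $b\in\{0,1\}$, the three terms
\begin{align}
 &\E_s\KL\big(P_s(J_r\mid X^b)\,\|\,\Pr(J_r\mid J_{<r},X^b)\big)\,,\label{D2}\\
 &\E_s\KL\big(P_s(Z_r\mid J_r,X^b_r)\,\|\,\Pr(Z_r\mid J_r)\big)\,,\label{D3}\\
 &\E_s\KL\big(P_s(M_r\mid J_r,X^b_r,Z_{\le r})\,\|\,P_s(M_r\mid J_r,X^b_r)\big)\,.\label{D4}
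\end{align}
\end{definition}

All seven terms are non-negative. Since $(J_r,Z_r)$ is independent of $J_{<r}$, the averages of (\ref{D1}) and (\ref{D2}) over $s$ are the terms of $\alpha_r$, and those of (\ref{D3}) and (\ref{D4}) are the terms of $\beta_r^b$. Thus,
\begin{equation}\label{eq:defect}
 \E[\varepsilon_r(S_r)]=\alpha_r+\beta^0_r+\beta^1_r\,.
\end{equation}

Given gates $v_0,\dots,v_{m-1}$ of $F$, not necessarily distinct, we call a pair $(j,j')$ \emph{wrong} if
\[
 \type(\lca(v_j,v_{j'}))\ne\type(j,j')\,.
\]
The central step of the proof is that a small defect leads to few wrong pairs.

\begin{lemma}\label{lem:types}
Let $r$ be an active level, and let $s$ be a value of $S_r$ with $\varepsilon_r(s)\le\eta^2$. Set $v_j:=v(s,j)$ if $P_s[J_r=j]>0$, and $v_j:=u(s)$ otherwise. Then the wrong pairs have $\omega$-measure at most $2^{-12}$.
\end{lemma}
\begin{proof}
Write $P:=P_s$. Call an index $j$ \emph{possible} if $P[J_r=j]>0$. Call an outcome $a$ \emph{frequent} for such an index if $P[M_r=a\mid J_r=j]\ge\frac16$. By (\ref{D1}) and (\ref{eq:pinsker}), at most $\eta m$ indices are not possible, so the pairs containing such an index have $\omega$-measure at most $2\eta$.

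Fix $b\in\{0,1\}$, and let $\mathcal W$ be the set of wrong pairs of type $b$ in which both indices are possible. Since $2\eta+2\cdot768\eta\le2^{-12}$, it suffices to show $\omega(\mathcal W)\le768\eta$.

\medskip\noindent\textit{Claim:} For each $(j,j')\in\mathcal W$, there are outcomes $a$ and $a'$, frequent for $j$ and $j'$, respectively, such that no configuration $x$ satisfies both
\[
 P[X^b=x,\ J_r=j,\ M_r=a]>0\quad\text{and}\quad P[X^b=x,\ J_r=j',\ M_r=a']>0\,.
\]

\noindent\textit{Proof of the claim:} Say that $x$ \emph{admits} a node $w$ if, at each proper ancestor of $w$ of type $1-b$, it selects the child that leads to $w$. If $T_w(\Pi)=*$, then $X^b$ admits $w$. If $T_w(\Pi)=1-b$, then $X^b$ does not admit $w$. Let $w:=w(s,j)$ and $w':=w(s,j')$. As the pair is wrong, the gate $z:=\lca(v_j,v_{j'})$ has type $1-b$.

\textbf{Case 1:} Neither of $w$ and $w'$ is an ancestor of the other. Then the paths to $w$ and $w'$ separate at $z$, so no $b$-configuration admits both nodes. We take $a=a'=*$.

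\textbf{Case 2:} One of the nodes is an ancestor of the other. By symmetry, let $w$ be an ancestor of $w'$, so $z=v_j$. If $w$ were a leaf, then $w=w'$ would be a value of $\Pi$ both for $J_r=j$ and for $J_r=j'$, contradicting Lemma~\ref{lem:size}. Since $w$ is a marker, the outcome $\type(v_j)=1-b$ is thus frequent for $j$. Every configuration that admits $w'$ also admits $w$. Hence, we can take $a=1-b$ and $a'=*$. This proves the claim.

\medskip
We will show that, for most pairs of type $b$, a configuration $x$ as excluded by the claim does exist. Consider the random tuple
\[
 V:=(Z_{<r};\,J_r,X^b_r,J'_r,U_r)\,.
\]
The \emph{mirror image} of a tuple $y=(\zeta;j,\xi,j',\xi')$ is $\bar y:=(\zeta;j',\xi',j,\xi)$ if $\type(j,j')=b$, and $\bar y:=y$ otherwise. As $s$ fixes $J_{<r}$, a tuple determines a configuration $X^b$ via (\ref{eq:X}), and its mirror image determines the same one. We derive three estimates from the bound on the defect.

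First, draw $X^b$ from $P$ and then $J_r$ from $\Pr(J_r\mid J_{<r},X^b)$. By Lemma~\ref{lem:mirror}, the distribution of the resulting tuple is the average of the distributions of $V$ and $\bar V$ under $P$. The relative entropy of the distribution of $V$ with respect to this average is (\ref{D2}). By (\ref{eq:pinsker}), every set $E$ of tuples therefore satisfies
\begin{equation}\label{eq:swap}
 \big|P[V\in E]-P[\bar V\in E]\big|\le2\eta\,.
\end{equation}

Secondly, let $\nu_j$ be the distribution of $X^b_r$ under $P$ given $J_r=j$; if $j$ is not possible, take $\nu_j:=\mu^b_{k-r}$. Define
\[
 Q(j,\xi,j',\xi'):=\omega(j,j')\,\nu_j(\xi)\,\mu_{k-r}^{\type(j,j')}(\xi')\,.
\]
By the chain rule, $\KL(P(J_r,X^b_r,J'_r,U_r)\,\|\,Q)$ is the sum of (\ref{D1}) and (\ref{D3}). So for every set $E$ of tuples that is defined in terms of the last four entries,
\begin{equation}\label{eq:Q}
 \big|P[V\in E]-Q(E)\big|\le\eta\,.
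\end{equation}

Thirdly, for a possible index $j$ and an outcome $a$, let $G(j,a)$ be the set of all $\xi$ with $\nu_j(\xi)>0$ and $P[M_r=a\mid J_r=j,X^b_r=\xi]\ge\frac1{12}$. We have $P[M_r=a\mid J_r=j]\le\nu_j(G(j,a))+\frac1{12}$, and hence
\begin{equation}\label{eq:G}
 \nu_j(G(j,a))\ge\tfrac1{12}\qquad\text{if $a$ is frequent for $j$.}
\end{equation}
Call a tuple $y=(\zeta;j,\xi,j',\xi')$ \emph{regular} if $P[V=y]>0$ and $P[V=y,M_r=a]>0$ for every $a$ with $\xi\in G(j,a)$. If $y$ has positive probability but is not regular, then the relative entropy in (\ref{D4}) at $y$ is at least $\log\frac{12}{11}\ge\frac1{12}$. Thus, $V$ fails to be regular with probability at most $12\eta^2\le\eta$. Together with (\ref{eq:swap}), this gives
\begin{equation}\label{eq:regular}
 P[\,V\text{ or }\bar V\text{ is not regular}\,]\le4\eta\,.
\end{equation}

Now we combine the estimates. For each $(j,j')\in\mathcal W$, fix outcomes $a,a'$ as in the claim, and write $G_{jj'}:=G(j,a)$ and $G'_{jj'}:=G(j',a')$. Define
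\begin{align*}
 E_1&:=\{(\zeta;j,\xi,j',\xi'):(j,j')\in\mathcal W,\ \xi'\in G'_{jj'}\}\,,\\
 E_2&:=\{(\zeta;j,\xi,j',\xi')\in E_1:\xi\in G_{jj'}\}\,.
\end{align*}
If some $y\in E_2$ and its mirror image were both regular, the configuration determined by them would contradict the claim. Hence, (\ref{eq:regular}) and (\ref{eq:Q}) imply $Q(E_2)\le5\eta$. Under $Q$, the entries $\xi$ and $\xi'$ are independent given $(j,j')$. So (\ref{eq:G}) yields $Q(E_1)\le12\,Q(E_2)\le60\eta$.

Let $\bar E_1$ be the set of mirror images of the tuples in $E_1$. Applying (\ref{eq:Q}), (\ref{eq:swap}) and again (\ref{eq:Q}), we obtain $Q(\bar E_1)\le64\eta$. On the other hand, the symmetry of $\omega$ and (\ref{eq:G}) give
\[
 Q(\bar E_1)=\sum_{(j,j')\in\mathcal W}\omega(j',j)\,\nu_{j'}(G'_{jj'})\ge\frac{\omega(\mathcal W)}{12}\,.
\]
We conclude that $\omega(\mathcal W)\le768\eta$.
\end{proof}

It remains to see that few wrong pairs force many alternations. This is where the choice of $\omega$ matters.

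\begin{lemma}\label{lem:path}
Let the gates $v_0,\dots,v_{m-1}$ be descendants of a gate $u$, and assume that the wrong pairs have $\omega$-measure at most $\gamma:=2^{-12}$. If $\ell(v_j)-\ell(u)\le R$ for at least $\frac78m$ indices $j$, then $R\ge\sqrt m/8$.
\end{lemma}
\begin{proof}
The wrong pairs form a symmetric set of measure at most $2\gamma$ under each of $\omega_1$ and $\omega_2$. In particular, there are at most $\gamma m^2$ wrong pairs $(j,e)$ with $j<m/2\le e$. At least $m/4$ indices $e\ge m/2$ satisfy $\ell(v_e)-\ell(u)\le R$. Fix one of them for which $(j,e)$ is wrong for at most $4\gamma m$ indices $j<m/2$. For $j<m/2$ and $0\le p<2^h$, define
\[
 \tau(j):=\ell(\lca(v_j,v_e))-\ell(u)\,,\qquad\sigma(p):=\tau(2p)+\tau(2p+1)\,.
\]
Then $\sigma$ takes integer values between $0$ and $2R$.

Let $j<j'<m/2$ have different parity, and assume that none of $(j,j')$, $(j,e)$ and $(j',e)$ is wrong. Then the type of $\lca(v_{j'},v_e)$ differs from the types of $\lca(v_j,v_{j'})$ and $\lca(v_j,v_e)$. For any three nodes of a rooted tree, two of the three pairwise lowest common ancestors coincide and are an ancestor of the third. Hence, $\lca(v_{j'},v_e)$ is a descendant of $\lca(v_j,v_e)$ of different type, and $\tau(j)<\tau(j')$.

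Consequently, for $p<p'$ we have $\sigma(p)<\sigma(p')$ unless one of the six pairs
\begin{equation}\label{eq:six}
 (2p,2p'+1)\,,\quad(2p+1,2p')\,,\quad(j,e)\ \text{ for }j\in\{2p,2p+1,2p',2p'+1\}
\end{equation}
is wrong.

View $p$ and $p'$ as strings of $h$ bits. Choose $i\in\{1,\dots,h\}$ and then a prefix $\rho\in\{0,1\}^{i-1}$ uniformly. Let $p$ and $p'$ be independent uniform extensions of $\rho0$ and $\rho1$, respectively. The first two pairs in (\ref{eq:six}) are distributed as $\omega_2$ conditioned on two disjoint events of probability $\frac1{16}$ each. So the probability that one of them is wrong is at most $32\gamma$. A uniformly chosen one of the four indices $j$ in (\ref{eq:six}) is uniform on $\{0,\dots,m/2-1\}$. So the other four pairs contribute at most $4\cdot8\gamma$. Altogether,
\begin{equation}\label{eq:order}
 \Pr[\sigma(p)\ge\sigma(p')]\le64\gamma\,.
\end{equation}

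Given $(i,\rho)$, let $\pi_0$ and $\pi_1$ be the distributions of $\sigma(p)$ and $\sigma(p')$. Set $\pi(x):=\min\{\pi_0(x),\pi_1(x)\}$ and $\lambda:=\sum_x\pi(x)$. The conditional probability of $\sigma(p)\ge\sigma(p')$ is at least $\sum_{x\ge x'}\pi(x)\pi(x')\ge\lambda^2/2$. By (\ref{eq:order}), we get $\E[\lambda]\le\sqrt{128\gamma}<0.2$.

Now let $B=(B_1,\dots,B_h)$ be uniform on $\{0,1\}^h$. Given $B_{<i}=\rho$, the best prediction of $B_i$ from $\sigma(B)$ errs with probability $\lambda/2$. On average over $i$ and $\rho$, this is less than $0.1$. The binary entropy function is concave, and it is smaller than $\frac12$ on $[0,0.1]$. Thus, Fano's inequality yields
\[
 H(B\mid\sigma(B))=\sum_{i=1}^hH(B_i\mid B_{<i},\sigma(B))\le h/2\,.
\]
Hence, $\log(2R+1)\ge H(\sigma(B))\ge h/2$, i.e., $2R+1\ge\sqrt m/2$. For $m\ge16$, this implies $R\ge\sqrt m/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
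Choose an active level $r$ uniformly at random, and draw $s$ from the distribution of $S_r$. By (\ref{eq:defect}) and Lemmata~\ref{lem:beta} and~\ref{lem:active}, the expected defect is at most
\[
 \theta+\frac{2\delta k}{N}\le\theta+\frac{12\delta}{\theta}\le2\theta\,.
\]
So with probability at least $\frac12$, we have $\varepsilon_r(s)\le4\theta=\eta^2$.

Consider such $r$ and $s$ and the gates $v_j$ of Lemma~\ref{lem:types}. By Lemma~\ref{lem:depth}, they are descendants of $u(s)$. By Markov's inequality, the indices $j$ with $\ell(v_j)-\ell(u(s))>16\Delta_r(s)$ have probability at most $\frac1{16}$ under $P_s(J_r)$. By (\ref{D1}) and (\ref{eq:pinsker}), there are at most $(\frac1{16}+\eta)m\le\frac m8$ of them. Lemmata~\ref{lem:types} and~\ref{lem:path} now give $16\Delta_r(s)\ge\sqrt m/8$.

Progress is never negative, so Lemmata~\ref{lem:depth} and~\ref{lem:active} imply
\[
 A(F)\ge\frac13\cdot N\cdot\frac12\cdot\frac{\sqrt m}{128}\ge\frac{\theta k\sqrt m}{4608}\ge\delta k\sqrt m\,.\qedhere
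\]
\end{proof}

\section{Constructing Hard Functions}\label{sec:hard}

For a given depth bound $d$, Theorem~\ref{thm:main} suggests taking $m$ polynomial in $d/\log n$. To obtain one function that is hard for all $d$ simultaneously, we reserve a part of the variables for each number of levels.

\begin{definition}
Let $n\ge96$. For each integer $k\ge1$ with $n^{1/k}\ge96$, set $n_k:=\frac n{k(k+1)}$, and let $m_k$ be the largest power of two with $m_k^k\le n_k$. Take $\lfloor n_k/m_k^k\rfloor$ copies of $f_{m_k,k}$ for each such $k$, all on disjoint sets of variables. The function $\varphi_n$ is the conjunction of all these copies and of as many further variables as are needed to have $n$ variables in total.
\end{definition}

This is possible since $\sum_kn_k\le n$. The function $\varphi_n$ has a monotone read-once formula and depends on all its variables, so its formula size is exactly $n$. The copies for a fixed $k$ contain at least $n_k/2$ variables. Moreover, $k(k+1)\le3^k$ implies
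\begin{equation}\label{eq:mk}
 m_k\ge n^{1/k}/6\ge16\,.
\end{equation}

\begin{theorem}\label{thm:lower}
There is a constant $0<c\le1$ such that the following holds for all sufficiently large $n$ and all $d$ with $2\log n\le d\le n^{1/4}$. Every formula $F$ for $\varphi_n$ with $A(F)\le d$ satisfies
\[
 L(F)\ge n^{1+c/\log(d/\log n)}\,.
\]
\end{theorem}
\begin{proof}
Choose a constant $z_0\ge7$ such that $\delta2^{z/4}>3z$ for all $z\ge z_0$, and let $n\ge2^{z_0}$. Set
\[
 q:=\frac d{\log n}\,,\qquad y:=\max\{z_0,4\log q\}\,,\qquad k:=\Big\lfloor\frac{\log n}y\Big\rfloor\,,\qquad z:=\frac{\log n}k\,.
\]
Since $2\le q\le n^{1/4}$, we have $y\le\log n$ and $y\le z_0\log q$. Hence, $k\ge1$ and
\begin{equation}\label{eq:k}
 k\ge\frac{\log n}{2z_0\log q}\,.
\end{equation}
Moreover, $z\ge y$ and $n^{1/k}=2^z\ge96$, so $\varphi_n$ contains copies of $f_{m_k,k}$. By (\ref{eq:mk}),
\[
 \delta k\sqrt{m_k}\ge\tfrac13\delta k2^{z/2}>kz2^{z/4}\ge q\log n=d\,.
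\]

Consider one of these copies and set all other variables to $1$. This turns $F$ into a formula for $f_{m_k,k}$ of alternation depth at most $d$. By Theorem~\ref{thm:main}, at least $2^{\delta k}m_k^k$ leaves of $F$ are labeled by variables of this copy. This holds for each of the copies, and every other variable labels at least one leaf. Therefore,
\[
 L(F)\ge n\Big(1+\frac{2^{\delta k}-1}{2k(k+1)}\Big)\,.
\]
The sequence $\frac1k\log\big(1+\frac{2^{\delta k}-1}{2k(k+1)}\big)$ is positive and converges to $\delta$, so its infimum $\delta'$ satisfies $0<\delta'\le\delta$. We obtain $L(F)\ge n2^{\delta'k}$. By (\ref{eq:k}), the theorem holds with $c:=\delta'/(2z_0)$.
\end{proof}

Together with Theorem~\ref{thm:BB}, this solves the Formula Restructuring Problem up to the constant in the exponent.

\begin{theorem}\label{thm:tradeoff}
For all sufficiently large $n$ and all $d$ with $6\log n\le d\le n^{1/4}$, we have
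\[
 L^*(n,d)=n^{1+\Theta(1/\log(d/\log n))}\,,
\]
where the implied constants are absolute. The same estimate holds for the minimum size of a formula of depth at most $d$ for $\varphi_n$.
\end{theorem}
\begin{proof}
The lower bound is Theorem~\ref{thm:lower}. For the upper bound, let $q:=d/\log n$ and apply Theorem~\ref{thm:BB} with $\kappa:=\lfloor q/3\rfloor\ge2$. The resulting depth is at most $d$, and $1+\log(\kappa-1)\ge\log\kappa=\Omega(\log q)$.
\end{proof}

For example, every family of formulas of depth $\mathcal O(\log n)$ for the functions $\varphi_n$ has size $n^{1+\Omega(1)}$. Even at depth $\log^2n$, the optimum size is $n^{1+\Theta(1/\log\log n)}$.

The trade-offs in \cite{CW,CWS} concern the product of size and depth. We can determine its worst case as well.

\begin{theorem}
Every formula of size $n$ has an equivalent formula $F$ with $L(F)D(F)\le n2^{\mathcal O(\sqrt{\log n})}$. Every formula $F$ for $\varphi_n$ satisfies $L(F)D(F)\ge n2^{\Omega(\sqrt{\log n})}$.
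\end{theorem}
\begin{proof}
Let $d:=2^{\sqrt{\log n}}$. The first statement follows from Theorem~\ref{thm:BB} with $\kappa:=\lceil d\rceil+1$. For the second, let $n$ be large. If $D(F)>d$, we use $L(F)\ge n$. Otherwise, Theorem~\ref{thm:lower} gives $L(F)\ge n2^{c\sqrt{\log n}}$.
\end{proof}

\section{More General Circuits}\label{sec:general}

In a circuit, the output of a gate may be used several times. This can save gates, but it does not reduce the depth.

\begin{theorem}\label{thm:circuit}
For sufficiently large $n$, every circuit for $\varphi_n$ that consists of two-input \AND{} and \OR{} gates and of \NOT{} gates has depth at least $(1+c)\log n$, even if \NOT{} gates are not counted.
\end{theorem}
\begin{proof}
A circuit of depth $d$ can be unfolded into a formula of depth at most $d$ and size at most $2^d$. If $d>2\log n$, we are done since $c\le1$. Otherwise, Theorem~\ref{thm:lower} with depth bound $2\log n$ yields $2^d\ge n^{1+c}$.
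\end{proof}

If all arrival times are $0$, then $W=n$. Hence, no delay bound of the form $(1+o(1))\log W$, such as (\ref{eq:BH}), extends from \aop s to all read-once formulas.

\begin{rem}
The size bound of Theorem~\ref{thm:lower} also holds in two other models.

First, consider a formula of depth $d$ whose \AND{} and \OR{} gates have unbounded fan-in. Replacing each gate by a binary tree preserves the number of leaves and gives alternation depth at most $d$.

Secondly, replace $\land$ by $\times$ and $\lor$ by $+$ in the read-once formula for $\varphi_n$. The resulting polynomial is positive at a point of $\{0,1\}^n$ if and only if $\varphi_n$ has value $1$ there. Given an arithmetic formula for it over $\{+,\times\}$ with positive constants, we reverse the replacement and set all constants to $1$. This yields a formula for $\varphi_n$ without increasing size or depth.
\end{rem}

\begin{rem}
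Our proof does not cover \textsc{Xor} gates or arithmetic formulas with subtraction. The claim in the proof of Lemma~\ref{lem:types} needs that, at each gate, one of the two configurations alone selects the next node. We leave open whether Theorems~\ref{thm:tradeoff} and~\ref{thm:circuit} hold in these models, as well as the best possible constant in Theorem~\ref{thm:circuit}.
\end{rem}

\end{document}
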